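\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cantor}{{}^\omega 2}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\one}{\mathbf 1}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}

\title[KL-randomness is weaker than ML-randomness]{Kolmogorov--Loveland randomness is weaker than Martin-L\"of randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A bit sequence is Kolmogorov--Loveland random if no computable strategy wins an unbounded amount by betting on its bits, in an order that the strategy chooses during the play. Each Martin-L\"of random sequence has this property. Muchnik, Semenov and Uspensky asked in 1998 whether the converse holds.

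We show that it fails. In fact, some sequence that is not Martin-L\"of random is Kolmogorov--Loveland random relative to almost every oracle. The sequence satisfies infinitely many systems of parity checks, which a strategy either reads too early or cannot detect. We obtain the checks by the method that Monin and Nies used for mass problems related to the Gamma question: list decoding turns a positive density into a list of constant size, and the list is removed by a non-uniform choice of a block.

We also show that the gap between the two notions is narrow. If $X$ is Kolmogorov--Loveland random and $g$ is an order function, then $K(X\uh n)\ge n-g(n)$ for almost all $n$. Merkle, Miller, Nies, Reimann and Stephan had proved this for $\Delta^0_2$ sequences.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic aim of algorithmic randomness is to make precise the intuition that one cannot get rich by betting on a random sequence. The central notion of the area, Martin-L\"of randomness, has a characterisation of this kind. However, the capital of the gambler in that characterisation is only approximable from below. One would like to know whether a gambler who actually computes the bets can do equally well.

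A computable gambler who has to proceed from left to right cannot. Muchnik, Semenov and Uspensky~\cite{MSU}, following ideas of Kolmogorov and Loveland on selection rules, allowed the gambler to choose the next position depending on the bits seen so far. They asked whether the resulting randomness notion is the one of Martin-L\"of. The question was taken up in the problem lists~\cite{AK,MillerNies} and in the books~\cite{DH,Nies}, and became one of the main open problems of the field.

Our purpose is to answer it in the negative. The subsections below give the definitions, review the partial answers, and explain how error-correcting codes enter the proof.

\subsection{Defining Kolmogorov--Loveland randomness}
A \emph{history} is a finite sequence $\tau=\langle (i_0,b_0),\dots,(i_{n-1},b_{n-1})\rangle$, where the $i_l\in\omega$ are distinct positions and the $b_l$ are bits. We write $\operatorname{dom}\tau$ for the set of these positions, and $[\tau]$ for the set of $X\in\cantor$ such that $X(i_l)=b_l$ for each $l<n$.

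A \emph{strategy} is a partial function $S$ that maps a history $\tau$ to a position $i\notin\operatorname{dom}\tau$ and a rational stake $\rho\in[-1,1]$. Its capital is given by
\[ M(\langle\rangle)=1,\qquad M(\tau^\frown(i,b))=(1+(-1)^b\rho)\,M(\tau). \]
In the play on $X$ the history $\tau$ is followed by $\tau^\frown(i,X(i))$, and we say that $S$ \emph{reads}~$i$. The play stops if $S(\tau)$ is undefined. The strategy \emph{succeeds} on $X$ if its capital is unbounded in this play. One says that $X$ is \emph{Kolmogorov--Loveland random} (KL-random) if no partial computable strategy succeeds on $X$. Total strategies, or computable real stakes, yield the same notion; see~\cite{MMNRS,Nies}. The definition relativises to an oracle in the usual way.

Let $\lambda$ be the uniform measure on $\cantor$. A \emph{Solovay test} is a sequence of uniformly c.e.\ open sets $V_r$ with $\sum_r\lambda(V_r)<\infty$. A sequence $X$ is Martin-L\"of random (ML-random) iff for each such test it lies in only finitely many $V_r$. Equivalently, $n-K(X\uh n)$ is bounded from above, where $K$ is prefix-free complexity. An \emph{order function} is a computable function $\omega\to\omega$ that is nondecreasing and unbounded.

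\subsection{Partial answers}\label{ss:partial}
Several results indicate that the two notions are close. Muchnik~\cite{MSU} showed that $X$ is not KL-random if $K(X\uh n)\le n-g(n)$ for some order function $g$ and almost all $n$. Merkle, Miller, Nies, Reimann and Stephan~\cite{MMNRS} proved that KL-random sequences have effective dimension~$1$, and that in any computable splitting of a KL-random sequence, at least one half is ML-random. For $\Delta^0_2$ sequences they obtained more: both halves are ML-random, and $K(X\uh n)\ge n-g(n)$ for each order function $g$ and almost all $n$.

In the other direction, Kastermans and Lempp~\cite{KL} separated ML-randomness from injective randomness, where the order of the positions does not depend on the sequence. Bienvenu, H\"olzl, Kr\"aling and Merkle~\cite{BHKM} refined this work. The strongest result we know of for adaptive strategies is due to Petrovi\'c~\cite{P24}. He showed that no finite set of strategies is guaranteed to reach a prescribed capital on all members of each effectively open set of small enough measure. This does not yield a sequence that defeats all strategies. He also showed that ML-randomness \emph{is} characterised by computable gamblers who may bet on general clopen sets instead of single bits~\cite{P21}.

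\subsection{The separation and its extent}
Our main result, Theorem~\ref{thm:main}, implies that
\begin{center}
\emph{there is a KL-random sequence that is not ML-random.}
\end{center}
The sequence we obtain is even KL-random relative to almost every oracle. So it does not help the gambler to toss coins. (For left-to-right betting, gamblers with a random oracle were studied by Bienvenu, Delle Rose and Steifer~\cite{BDS}.) The proof also shows that ``at least one half'' in the splitting theorem cannot be improved to ``both halves'' (Corollary~\ref{cor:half}).

Thus $n-K(X\uh n)$ can be unbounded from above for a KL-random $X$. In Theorem~\ref{thm:K} we show that it is nonetheless eventually below each order function. This removes the $\Delta^0_2$ hypothesis from the complexity bound of~\cite{MMNRS}.

\subsection{Density and list decoding}
Monin~\cite{Monin} answered the Gamma question by means of list decoding~\cite{Elias}. Monin and Nies~\cite[Section~3]{MN} developed his argument into a method for passing from a hypothesis on density to an exact combinatorial statement. It has two steps. A list-decodable code reduces the density hypothesis to a list of candidates of constant size $L$. Then the messages are cut into blocks, and the list is removed by choosing one block non-uniformly.

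We use these two steps as follows. Suppose a strategy leaves a fraction $\gamma>0$ of a finite set $F$ of positions unread. We want to impose many parity checks on the bits in $F$ without the strategy noticing. This works if the unread columns of the check matrix have full rank. When $\gamma<1/2$, the Plotkin bound shows that no binary matrix with many rows guarantees this. With a list-decodable code, the loss of rank is less than a constant $L$ that depends only on $\gamma$. We cut the rows into many more than $L$ blocks. Then some block loses no rank at all, except on a set of plays of small measure.

To apply the method we need sets $F$ for which the density hypothesis holds. They are provided by Lemma~\ref{lem:dich}, which is the other main ingredient of the proof.

\section{Describing all strategies by a single process}

Let $(S_e^Y)_{e\in\omega}$ be an effective list of the partial computable strategies with oracle $Y$; an illegal move counts as divergence. Let $S^Y=S_e^{Y'}$ if $Y=0^e1Y'$, and let $S^Y$ be nowhere defined if $Y=0^\omega$. We work in the space
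\[ \Omega=\cantor\times\cantor \quad\text{with the measure}\quad \mu=\lambda\times\lambda . \]
A point $w=(Y,X)$ stands for the play of $S^Y$ on $X$. We write $\ol E=\Omega\setminus E$. A function of $X$ will also be viewed as a function on $\Omega$.

We simulate the play in steps. By slowing down the simulation, we may assume that at most one position is read in each step, and that during the first $t$ steps only $Y\uh t$ is consulted and only positions below $t$ are read.

\begin{definition}
Let $\tau_t(w)$ be the history and $M_t(w)$ the capital after $t$ steps. A \emph{$t$-cell} is a class of points $w=(Y,X)$ that have the same value of $(Y\uh t,\tau_t(w))$. Let
\[ W=\{w\colon \lim\nolimits_t M_t(w)=\infty\}. \]
\end{definition}

\begin{fact}\label{fact}
\begin{itemize}
\item[(i)] The $t$-cell with value $(\sigma,\tau)$ is $[\sigma]\times[\tau]$. The $(t+1)$-cells refine the $t$-cells.
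\item[(ii)] If $h$ is constant on each $t$-cell and $t\le t'$, then $\int hM_{t'}\,d\mu=\int hM_t\,d\mu$. Moreover, $\sup_tM_t<\infty$ holds $\mu$-almost everywhere.
\item[(iii)] If $\lambda\{Y\colon (Y,X)\in W\}=0$, then $X$ is KL-random relative to almost every oracle. In particular, $X$ is KL-random.
\end{itemize}
\end{fact}

\begin{proof}
(i) All points of $[\sigma]\times[\tau]$ give the same answers to the queries made in the first $t$ steps.

(ii) One passes from a $t$-cell to the $(t+1)$-cells inside it by splitting according to $Y(t)$, and then possibly according to a new bit of $X$ on which a fair bet is placed. So $(M_t)$ is a nonnegative martingale for these partitions. Such a martingale is almost surely bounded.

(iii) We use the familiar savings trick. Given a strategy with capital $M$, let $M^{(n)}$ be this capital, frozen when it first reaches $4^n$. Then $\sum_{n\ge1}2^{-n}M^{(n)}$ is rational at each history. It is the capital of a strategy that is obtained uniformly from the given one and reads the same positions, and it tends to infinity whenever $M$ is unbounded. So if the conclusion fails, there is an $e$ such that the capital of $S_e^{Y'}$ on $X$ tends to infinity for a set of $Y'$ of positive measure. For these $Y'$ we have $(0^e1Y',X)\in W$.
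\end{proof}

\begin{definition}
Let $U_i^t=\{w\colon i\notin\operatorname{dom}\tau_t(w)\}$ and $U_i=\bigcap_tU_i^t$. For a finite nonempty set $F\subseteq\omega$ let
\[ u_F^t=\frac1{|F|}\sum_{i\in F}\one_{U_i^t},\qquad u_F=\frac1{|F|}\sum_{i\in F}\one_{U_i},\qquad D(F,t)=\{w\colon u^t_F(w)=0\}. \]
\end{definition}

In words, $u_F$ is the fraction of $F$ that is never read, and $D(F,t)$ is the event that all of $F$ has been read after $t$ steps. For each $w$, the sequence $u^t_F(w)$ is nonincreasing and eventually equal to $u_F(w)$.

\section{Separation of the two randomness notions}

We start with three lemmas. The first provides large finite sets $F$ such that most plays either read all of $F$ by a known time, or never read some fixed fraction of it. Two features will be essential. The sets are found effectively from their size, and the alternative that applies to a play is governed by a single set $Z$.

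\begin{lemma}\label{lem:dich}
There is a Borel set $Z\subseteq\Omega$ as follows. For each rational $\eps>0$ and each $b\in\omega$, there are a rational $\gamma\in(0,1)$ and an algorithm that, given a sufficiently large $N$, outputs a number $t$ and a set $F\subseteq[b,t)$ of size $N$ such that
\[ \mu(Z\setminus D(F,t))<\eps\qquad\text{and}\qquad \mu(\ol Z\cap\{u_F<\gamma\})<\eps . \]
\end{lemma}

No uniformity in $\eps$ is claimed.

\begin{proof}
Let $\alpha=\liminf_i\mu(U_i)$. By weak compactness, there are $i_0<i_1<\cdots$ such that $\mu(U_{i_n})\to\alpha$ and the functions $\one_{U_{i_n}}$ converge weakly in $L^2(\mu)$ to a Borel function $p\colon\Omega\to[0,1]$. Then $\int p\,d\mu=\alpha$. We let
\[ Z=\{w\colon p(w)=0\}. \]
Note that $\mu(U_{i_n}\cap Z)\to\int_Zp\,d\mu=0$. As in the proof of the Banach--Saks theorem, we pass to a subsequence so that for all $n$ and all $m<n$,
\[ \mu(U_{i_n}\cap Z)\le2^{-n}\qquad\text{and}\qquad |\langle\one_{U_{i_n}}-p,\ \one_{U_{i_m}}-p\rangle|\le2^{-n}. \]
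For $F=\{i_n,\dots,i_{n+N-1}\}$ it follows that
\begin{equation}\label{eq:BS}
\|u_F-p\|_2^2\le \frac1N+2^{-n}\qquad\text{and}\qquad\mu(Z\cap\{u_F>0\})\le2^{1-n}.
\end{equation}

Now let $\eps$ and $b$ be given, and let $\eta=\eps/3$. Choose a rational $\gamma\in(0,1)$ such that $\mu\{0<p<2\gamma\}<\eta$, and let $\delta=\eta\gamma/2$. Choose the following finite objects:
\begin{itemize}
\item a rational-valued function $q$ on $\Omega$, depending on finitely many bits, such that $\|q-p\|_1<\delta$;
\item a clopen set $Z'$ such that $\mu(Z\triangle Z')<\eta$;
\item a number $b'\ge b$ such that $\mu(U_i)>\alpha-\delta$ for \emph{all} $i\ge b'$.
\end{itemize}
On input $N$, the algorithm searches for $t$ and a set $F\subseteq[b',t)$ of size $N$ such that
\begin{equation}\label{eq:search}
\int(u_F^t-q)^+\,d\mu<2\delta\qquad\text{and}\qquad\mu(Z'\setminus D(F,t))<2\eta .
\end{equation}
Here $x^+=\max(x,0)$. These conditions are decidable.

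The search terminates if $N>\delta^{-2}$. To see this, take $F$ as in (\ref{eq:BS}) with $n$ large. Then $\min F\ge b'$ and $\|u_F-p\|_1\le\|u_F-p\|_2<\delta$. So $\int(u_F-q)^+d\mu<2\delta$. Also $\mu(Z'\cap\{u_F>0\})<2\eta$. By dominated convergence, (\ref{eq:search}) holds for large $t$.

Let now $F,t$ be any pair found by the search. Clearly $\mu(Z\setminus D(F,t))<3\eta=\eps$. Since $u_F\le u^t_F$, we have $\int(u_F-p)^+d\mu<3\delta$. By the choice of $b'$ we have $\int u_F\,d\mu>\alpha-\delta$, that is, $\int(p-u_F)\,d\mu<\delta$. Therefore
\[ \int(p-u_F)^+\,d\mu=\int(p-u_F)\,d\mu+\int(u_F-p)^+\,d\mu<4\delta . \]
At each point of $\ol Z\cap\{u_F<\gamma\}$ we have $0<p<2\gamma$ or $p-u_F>\gamma$. By Markov's inequality, this set has measure less than $\eta+4\delta/\gamma=\eps$.
\end{proof}

The second lemma is the form of the method of~\cite{MN} that we need. Part (i) is the standard existence result for linear codes that are list-decodable from erasures; see Guruswami~\cite{Gur}. We include the short proof.

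\begin{lemma}\label{lem:code}
Let $\gamma\in(0,1)$. Let $L,n,r,N$ be positive integers with $L>2/\gamma$ and $nr\le\gamma N/2$. There is an $nr\times N$ matrix $A$ over $\FF$ such that the following hold for each set $U$ of at least $\gamma N$ columns.
\begin{itemize}
\item[(i)] The space of row vectors $x$ such that $xA$ vanishes on $U$ has dimension less than $L$.
\item[(ii)] Cut $A$ into $n$ blocks $A_1,\dots,A_n$ of $r$ rows each. Then there are fewer than $L$ numbers $j$ such that the restriction of $A_j$ to $U$ has rank less than $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $A$ uniformly at random. If $x_1,\dots,x_L$ are linearly independent, then $x_1A,\dots,x_LA$ are independent and uniformly distributed. So they all vanish on a given $U$ with probability at most $2^{-L\gamma N}$. Hence (i) fails for some $U$ with probability at most
\[ 2^N\,2^{nrL}\,2^{-L\gamma N}\le2^{N(1-L\gamma/2)}<1 . \]
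Each $j$ as in (ii) yields a nonzero vector of the space in (i) that is supported on the $j$-th block. These vectors are linearly independent, so (i) implies (ii).
\end{proof}

\begin{definition}
Let $H$ be a matrix over $\FF$ with $r\ge1$ rows, whose columns are indexed by a finite set $F\subseteq\omega$. For $s\in\FF^r$ let
\[ C(H,s)=\{X\colon H\cdot(X\uh F)=s\}\qquad\text{and}\qquad f_{H,s}=2^r\,\one_{C(H,s)} . \]
Let $G^t(H)$ be the set of $w$ such that the restriction of $H$ to $F\setminus\operatorname{dom}\tau_t(w)$ has rank~$r$. Let $G(H)=\bigcap_tG^t(H)$.
\end{definition}

Thus $G(H)$ is the event that the columns that are never read have rank $r$. It is closed, and disjoint from each $D(F,t)$. Note also that the average of the functions $f_{H,s}$ over all $s$ is the constant $1$. The third lemma says that plays in $G(H)$ cannot detect the parity checks.

\begin{lemma}\label{lem:blind}
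Let $P=\bigcap_tP^t$, where $P^0\supseteq P^1\supseteq\cdots$ and each $P^t\subseteq G^t(H)$ is a union of $t$-cells. Let $\pi$ be a function of finitely many bits of $X$, all of them outside~$F$. Then for each $s$,
\[ \int_P\pi f_{H,s}\,d\mu=\int_P\pi\,d\mu . \]
In particular, this holds for $P=G(H)$.
\end{lemma}

\begin{proof}
Condition $\mu$ on a $t$-cell $[\sigma]\times[\tau]\subseteq G^t(H)$. The bits of $X$ outside $\operatorname{dom}\tau$ remain independent and fair. So $\pi$ and $f_{H,s}$ are independent. By the rank condition, $H\cdot(X\uh F)$ is uniformly distributed on $\FF^r$, so $f_{H,s}$ has mean $1$. Summing over the cells gives the equation for $P^t$. Now let $t\to\infty$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a Borel probability measure $\nu$ on $\cantor$ such that
\begin{itemize}
\item[(i)] no sequence in the support of $\nu$ is ML-random;
\item[(ii)] $\nu$-almost every sequence is KL-random, and in fact KL-random relative to $\lambda$-almost every oracle.
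\end{itemize}
\end{theorem}

We first outline the proof. The measure $\nu$ is obtained by conditioning $\lambda$ on sets $C_k=C(H_k,s_k)$ that involve disjoint sets of positions $F_k$.

In the first step (Claim~\ref{cl:block}) we choose $F_k$, a time $t_k$ and the matrix $H_k$. Most plays in $Z$ read all of $F_k$ by time $t_k$, and most plays outside $Z$ belong to $G(H_k)$.

In the second step (Claim~\ref{cl:potential}) we choose $s_k$. The bets made by time $t_k$ can be computed. So we can find a value of $s_k$ on which the plays that have read all of $F_k$ by then make almost no profit on average. The idea of letting a strategy use up positions before one commits to them is also central in~\cite{KL,P24}.

The set $C_k$ is computed from the number $r_k$ of checks and from non-uniform information that does not depend on $r_k$. By taking $r_k$ large we fit all the $C_k$ into one Solovay test (Claim~\ref{cl:test}).

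Finally, we show that almost surely a play does not win if it reads almost every $F_k$ in time (Claim~\ref{cl:read}), and also does not win otherwise (Claim~\ref{cl:unread}). The danger in the second case is a strategy that skips $F_k$, detects a later system of checks, and then returns to bet on $F_k$. This is improbable because the same set $Z$ is used at all stages.

\subsection*{The construction}
Fix $Z$ as in Lemma~\ref{lem:dich}, and let $t_0=r_0=0$. At stage $k\ge1$ we will define numbers $t_k>t_{k-1}$ and $r_k>r_{k-1}$, a set $F_k\subseteq[t_{k-1},t_k)$, a matrix $H_k$ of rank $r_k$ with $r_k$ rows and with columns indexed by $F_k$, and a vector $s_k$. We write
\begin{gather*}
C_k=C(H_k,s_k),\qquad f_k=f_{H_k,s_k},\\
D_k=D(F_k,t_k),\qquad G_k=G(H_k),\qquad B_k=\ol{D_k\cup G_k}.
\end{gather*}
So $D_k,G_k,B_k$ partition $\Omega$. Starting from $\pi_0=1$ and $h_0=0$, we let
\[ \pi_k=\pi_{k-1}f_k\qquad\text{and}\qquad h_k=(h_{k-1}+2^{-k})\,f_k\,\one_{D_k}. \]
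Let $\mu_k$ be the probability measure with density $\pi_k$ with respect to $\mu$. The set $D_k$ is a union of $t_k$-cells, on each of which $f_k$ is constant. So, by induction, $h_k$ is constant on each $t_k$-cell.

\medskip
\noindent\emph{Stage $k$.} Let $\eps_k=4^{-k}/\max\pi_{k-1}$. Since $\max\pi_l=2^{r_1+\dots+r_l}$ increases with $l$,
\begin{equation}\label{eq:transfer}
\mu(E)\le c\,\eps_k\quad\text{implies}\quad\mu_l(E)\le c\,4^{-k}\ \text{ for each }l<k .
\end{equation}
Apply Lemma~\ref{lem:dich} with $\eps=\eps_k$ and $b=t_{k-1}$ to obtain $\gamma$ and an algorithm. Fix integers $L>2/\gamma$ and $n>L$ such that $L/(n-L)<\eps_k$. For $1\le j\le n$ define a partial function $\psi_j$, which on input $r$ proceeds as follows.
\begin{itemize}
\item[(a)] Let $N=r^2$, and check that $nr\le\gamma N/2$. Run the algorithm on $N$ to obtain $F$ and $t$.
\item[(b)] Find the first matrix $A$ as in Lemma~\ref{lem:code}, and index its columns by $F$. Let $H=A_j$.
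\item[(c)] With $D=D(F,t)$, find the first $s\in\FF^r$ that minimises
\[ \Phi(s)=\int_D M_t\,(h_{k-1}+2^{-k})\,f_{H,s}\,d\mu+2^k\int_{\ol D}\pi_{k-1}\,f_{H,s}\,d\mu . \]
Output a code for the clopen set $C(H,s)$.
\end{itemize}
The functions $h_{k-1}$ and $\pi_{k-1}$ are given by fixed finite tables. The set $D$ and the rational-valued integrands in (c) are computed from $Y\uh t$ and $X\uh t$. So $\psi_j$ is partial computable, and it is defined for all large $r$.

Fix indices for $\psi_1,\dots,\psi_n$ in the standard list $(\varphi_e)$ of partial computable functions. After that, choose $r_k>r_{k-1}$ greater than all these indices, and so large that for $r=r_k$ step (a) yields a pair as in Lemma~\ref{lem:dich}. Call this pair $F_k,t_k$, and let $A$ be the matrix found in (b). Neither depends on $j$.

\begin{claim}\label{cl:block}
There is $j$ such that $A_j$ has rank $r_k$ and $\mu(\ol Z\setminus G(A_j))<2\eps_k$.
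\end{claim}

\begin{proof}
Let $E=\{u_{F_k}\ge\gamma\}$. By Lemma~\ref{lem:code}(ii), each point of $E$ lies outside $G(A_j)$ for fewer than $L$ numbers $j$. So $\sum_j\mu(E\setminus G(A_j))\le L$. By the same lemma for the set of all columns, at least $n-L$ blocks have rank $r_k$. One of them satisfies $\mu(E\setminus G(A_j))\le L/(n-L)<\eps_k$. It remains to recall that $\mu(\ol Z\setminus E)<\eps_k$.
\end{proof}

For such a $j$ let $H_k=A_j$, and let $s_k$ be the vector found in step (c) of the computation of $\psi_j(r_k)$. This ends stage $k$. We have ensured that
\begin{equation}\label{eq:types}
\mu(Z\setminus D_k)<\eps_k\qquad\text{and}\qquad\mu(\ol Z\setminus G_k)<2\eps_k .
\end{equation}

Let $\nu$ be the product measure under which each $X\uh F_k$ is uniformly distributed on the solutions of $H_kx=s_k$, and the remaining bits are fair. Its support is $\bigcap_kC_k$. Let $\mu_\infty=\lambda\times\nu$. Then $\mu_\infty$ agrees with $\mu_k$ on the events that depend only on $Y$ and $X\uh t_k$. Hence $\mu_k(E)\to\mu_\infty(E)$ for each clopen set $E$, and therefore
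\begin{equation}\label{eq:closed}
\mu_\infty(P)\ge\limsup\nolimits_k\mu_k(P)\quad\text{for each closed set }P .
\end{equation}

\subsection*{The verification}

\begin{claim}\label{cl:potential}
For each $k\ge 1$ we have $\int M_{t_k}h_k\,d\mu\le4$ and $\mu_k(B_k)\le4\cdot2^{-k}$.
\end{claim}

\begin{proof}
Let $I_k=\int M_{t_k}h_k\,d\mu$, so that $I_0=0$. Consider the function $\Phi$ that was used to choose $s_k$. The set $\ol{D_k}$ is the disjoint union of $G_k$ and $B_k$. By Lemma~\ref{lem:blind}, $\int_{G_k}\pi_{k-1}f_{H_k,s}\,d\mu$ does not depend on $s$. So $s_k$ also minimises
\[ \Psi(s)=\int_{D_k}M_{t_k}(h_{k-1}+2^{-k})f_{H_k,s}\,d\mu+2^k\int_{B_k}\pi_{k-1}f_{H_k,s}\,d\mu . \]
We have $\Psi(s_k)=I_k+2^k\mu_k(B_k)$. The average of $\Psi$ over all $s$ is at most
\[ \int M_{t_k}(h_{k-1}+2^{-k})\,d\mu+2^k\mu_{k-1}(B_k). \]
By Fact~\ref{fact}(ii), the integral equals $I_{k-1}+2^{-k}$. By (\ref{eq:types}) we have $\mu(B_k)<3\eps_k$, so $\mu_{k-1}(B_k)\le3\cdot4^{-k}$ by (\ref{eq:transfer}). Hence
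\[ I_k+2^k\mu_k(B_k)\le I_{k-1}+4\cdot2^{-k}. \]
By induction, the right hand side is at most $4(1-2^{-k})$.
\end{proof}

\begin{claim}\label{cl:test}
No sequence in $\bigcap_kC_k$ is ML-random.
\end{claim}

\begin{proof}
Let $V_r$ be the union of the clopen sets of measure at most $2^{-r}$ that are coded by a value $\varphi_e(r)$ with $e<r$. The sets $V_r$ are uniformly c.e.\ open, and $\lambda(V_r)\le r2^{-r}$. So they form a Solovay test. As $H_k$ has rank $r_k$, we have $\lambda(C_k)=2^{-r_k}$. By the choice of $r_k$, it follows that $C_k\subseteq V_{r_k}$ for each $k$.
\end{proof}

\begin{claim}\label{cl:read}
For each $m\ge1$ we have $\mu_\infty(W\cap\bigcap_{k\ge m}D_k)=0$.
\end{claim}

\begin{proof}
Let $k\ge m$ and $E_k=D_m\cap\dots\cap D_k$. By the definition of $h_k$ we have $h_k\ge2^{-m}f_m\cdots f_k\,\one_{E_k}$. So $\pi_k\one_{E_k}\le c\,h_k$, where $c=2^m\max\pi_{m-1}$ does not depend on $k$. The function $M_{t_k}\one_{E_k}$ depends only on $Y$ and $X\uh t_k$. Thus, by Claim~\ref{cl:potential},
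\[ \int_{E_k}M_{t_k}\,d\mu_\infty=\int_{E_k}M_{t_k}\pi_k\,d\mu\le4c . \]
By Fatou's lemma, $\liminf_kM_{t_k}$ is finite $\mu_\infty$-almost everywhere on $\bigcap_{k\ge m}D_k$.
\end{proof}

\begin{claim}\label{cl:unread}
For each $k\ge1$ we have $\mu_\infty(W\setminus D_k)\le5\cdot2^{-k}$.
\end{claim}

\begin{proof}
Let $P=\bigcap_{l\ge k}G_l$. For $c\in\omega$ let $P_c=P\cap\{\sup_tM_t\le c\}$. This set is the intersection of the decreasing sequence of sets
\[ P^t_c=\{\max\nolimits_{t'\le t}M_{t'}\le c\}\cap\bigcap_{l\ge k}G^t(H_l), \]
and $P^t_c$ is a union of $t$-cells. So $P_c$ is closed, and for each $l\ge k$ we can apply Lemma~\ref{lem:blind} with $H=H_l$ and $\pi=\pi_{l-1}$. This yields $\mu_l(P_c)=\mu_{l-1}(P_c)$. By (\ref{eq:closed}) we conclude that $\mu_\infty(P_c)\ge\mu_{k-1}(P_c)$.

The sets $P_c$ are disjoint from $W$. As $\mu_{k-1}$ is absolutely continuous with respect to $\mu$, Fact~\ref{fact}(ii) shows that $\mu_{k-1}(P_c)\to\mu_{k-1}(P)$ for $c\to\infty$. Hence
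\[ \mu_\infty(P\setminus W)\ge\mu_{k-1}(P). \]
On the other hand, by Lemma~\ref{lem:blind} and Claim~\ref{cl:potential},
\[ \mu_\infty(\ol{D_k})=\mu_k(\ol{D_k})=\mu_k(G_k)+\mu_k(B_k)\le\mu_{k-1}(G_k)+4\cdot2^{-k}. \]
Since $P\subseteq G_k\subseteq\ol{D_k}$, subtracting gives
\[ \mu_\infty(W\setminus D_k)\le\mu_{k-1}(G_k\setminus P)+4\cdot2^{-k}. \]
Finally, $G_k\setminus P\subseteq(Z\setminus D_k)\cup\bigcup_{l>k}(\ol Z\setminus G_l)$. So by (\ref{eq:types}) and (\ref{eq:transfer}),
\[ \mu_{k-1}(G_k\setminus P)\le4^{-k}+\sum_{l>k}2\cdot4^{-l}\le2^{-k}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, concluded]
Part (i) is Claim~\ref{cl:test}. By Claim~\ref{cl:unread} and the Borel--Cantelli lemma, $\mu_\infty$-almost every point of $W$ lies in $D_k$ for all but finitely many $k$. By Claim~\ref{cl:read}, this implies $\mu_\infty(W)=0$. By Fubini's theorem, $\lambda\{Y\colon(Y,X)\in W\}=0$ for $\nu$-almost every $X$. Part (ii) now follows from Fact~\ref{fact}(iii).
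\end{proof}

\subsection*{Subsequences of a KL-random sequence}
The parity checks can be confined to any infinite computable set. So the result of~\cite{MMNRS} that both halves of a KL-random $\Delta^0_2$ sequence are ML-random does not extend to all sequences.

\begin{cor}\label{cor:half}
For each infinite computable set $R$, there is a KL-random sequence $X$ whose subsequence along $R$ is not ML-random.
\end{cor}

\begin{proof}
In the proof of Lemma~\ref{lem:dich}, let the positions range over $R$ only, both in the definition of $\alpha$ and in the search. The construction then yields $F_k\subseteq R$ for each $k$. In Claim~\ref{cl:test}, admit only clopen sets that depend on positions in $R$. This gives a Solovay test for the subsequence.
\end{proof}

\section{Initial segment complexity of KL-random sequences}

We now show that the failure of ML-randomness in Theorem~\ref{thm:main} is necessarily slight.

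\begin{theorem}\label{thm:K}
Let $X$ be KL-random and let $g$ be an order function. Then $K(X\uh n)\ge n-g(n)$ for almost all $n$.
\end{theorem}

The proof rests on a lemma about tests whose components involve disjoint sets of positions. The race between two strategies in its second case is the argument behind the splitting theorem of~\cite{MMNRS}, and goes back to Muchnik~\cite{MSU}. What we add is to let bits of $X$ determine the splitting.

\begin{lemma}\label{lem:local}
Let $(J_m)$ be a computable sequence of disjoint finite intervals, and let $(z_m)$ be a computable sequence of distinct positions outside $\bigcup_mJ_m$. Let $V_m\subseteq{}^{J_m}2$ be uniformly c.e.\ sets with $|V_m|\le4^{-m-1}2^{|J_m|}$. If $X\uh J_m\in V_m$ for infinitely many $m$, then $X$ is not KL-random.
\end{lemma}

\begin{proof}
Call $m$ a \emph{hit} if $X\uh J_m\in V_m$, and in this case let $v(m)$ be the stage at which $X\uh J_m$ enters $V_m$. We may assume that nothing enters $V_m$ before stage $m$. The \emph{colour} of $m$ is the bit $X(z_m)$.

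Suppose first that almost all hits have the same colour $b$. Consider the strategy that reads $J_0,J_1,\dots$ with stake $0$ while enumerating the sets $V_m$. Whenever it discovers a hit $m$, it bets half of its capital on $X(z_m)=b$. It places infinitely many such bets and loses only finitely many. So it succeeds.

Now suppose that there are infinitely many hits of each colour. For $b\in\{0,1\}$ let
\[ T_b(m)=\min\{v(m')\colon m'>m\text{ is a hit of colour }b\}. \]
One can compute $T_b(m)$ by reading only positions $z_{m'}$ and intervals $J_{m'}$ of colour~$b$. We define a strategy $R_b$ that treats $m=0,1,\dots$ in turn. If $m$ has colour $1-b$, it first computes $T_b(m)$, reading the necessary new positions with stake $0$. At this point $J_m$ is still unread. Let $V$ be the part of $V_m$ enumerated by stage $T_b(m)$. If $V\neq\emptyset$, the strategy divides the amount $2^{-m-1}$ equally among the strings in $V$, and bets each share, bit by bit, on $X\uh J_m$ being that string. These amounts add up to at most the initial capital. If $m$ is a hit and $v(m)\le T_b(m)$, the return is at least $2^{-m-1}4^{m+1}=2^{m+1}$.

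Given $m_0$, let $m\ge m_0$ be a hit with $v(m)$ least possible. Then $v(m)\le T_b(m)$ for both $b$. So the strategy that bets on $J_m$ reaches a capital of at least $2^{m+1}$. As $m_0$ was arbitrary, $R_0$ or $R_1$ succeeds on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Choose a computable sequence $n_0<n_1<\cdots$ such that $g(n_{j+1})\ge n_j+2j+2$. Let $J'_j=[n_j,n_{j+2})$. Let $V'_j$ be the set of strings $X'\uh J'_j$, where $X'$ ranges over the sequences such that
\[ K(X'\uh n)<n-g(n)\quad\text{for some } n\in[n_{j+1},n_{j+2}). \]
The sets $V'_j$ are uniformly c.e. By Kraft's inequality, these sequences $X'$ form a set of measure at most $2^{-g(n_{j+1})}$. Hence
\[ |V'_j|\le2^{n_{j+2}-g(n_{j+1})}\le4^{-j-1}\,2^{|J'_j|}. \]
If the conclusion of the theorem fails, then $X\uh J'_j\in V'_j$ for infinitely many $j$. Fix $a<3$ such that infinitely many of these $j$ are congruent to $a$ modulo $3$. Lemma~\ref{lem:local} applies with $J_m=J'_{3m+a}$, $V_m=V'_{3m+a}$ and $z_m=n_{3m+a+2}$. So $X$ is not KL-random.
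\end{proof}

\section{Some open questions}

Our construction takes non-effective information about a weak limit at each stage. By the results of~\cite{MMNRS} recalled in Subsection~\ref{ss:partial}, the sequences in Corollary~\ref{cor:half} cannot be $\Delta^0_2$ when $R$ is co-infinite. So the following seems to require a different placement of the checks.

\begin{question}
Is every $\Delta^0_2$ KL-random sequence ML-random? Is this true at least for left-c.e.\ reals?
\end{question}

Theorem~\ref{thm:main} separates ML-randomness from KL-randomness relative to almost every oracle. It does not compare the latter notion with KL-randomness itself.

\begin{question}
Is every KL-random sequence KL-random relative to almost every oracle?
\end{question}

Finally, Lemma~\ref{lem:blind} relies on the fact that strategies and checks refer to the same digits.

\begin{question}
Suppose that the expansions of a real in base $2$ and in base $3$ are both KL-random. Is the real ML-random?
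\end{question}

\begin{thebibliography}{99}

\bibitem{AK} K.~Ambos-Spies and A.~Ku\v cera, \emph{Randomness in computability theory}, Computability Theory and its Applications, Contemp. Math. 257, Amer. Math. Soc., 2000, 1--14.

\bibitem{BDS} L.~Bienvenu, V.~Delle Rose and T.~Steifer, \emph{Probabilistic vs deterministic gamblers}, Proceedings of STACS 2022, LIPIcs 219.

\bibitem{BHKM} L.~Bienvenu, R.~H\"olzl, T.~Kr\"aling and W.~Merkle, \emph{Separations of non-monotonic randomness notions}, J. Logic Comput. 22 (2012), 701--715.

\bibitem{DH} R.~Downey and D.~Hirschfeldt, \emph{Algorithmic Randomness and Complexity}, Springer, 2010.

\bibitem{Elias} P.~Elias, \emph{Error-correcting codes for list decoding}, IEEE Trans. Inform. Theory 37 (1991), 5--12.

\bibitem{Gur} V.~Guruswami, \emph{List decoding from erasures: bounds and code constructions}, IEEE Trans. Inform. Theory 49 (2003), 2826--2833.

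\bibitem{KL} B.~Kastermans and S.~Lempp, \emph{Comparing notions of randomness}, Theoret. Comput. Sci. 411 (2010), 602--616.

\bibitem{MMNRS} W.~Merkle, J.~S. Miller, A.~Nies, J.~Reimann and F.~Stephan, \emph{Kolmogorov--Loveland randomness and stochasticity}, Ann. Pure Appl. Logic 138 (2006), 183--210.

\bibitem{MillerNies} J.~S. Miller and A.~Nies, \emph{Randomness and computability: open questions}, Bull. Symbolic Logic 12 (2006), 390--410.

\bibitem{Monin} B.~Monin, \emph{An answer to the Gamma question}, Proceedings of LICS 2018, 730--738.

\bibitem{MN} B.~Monin and A.~Nies, \emph{Muchnik degrees and cardinal characteristics}, J. Symbolic Logic 86 (2021), 471--498. First version on arXiv, December 2017.

\bibitem{MSU} An.~A. Muchnik, A.~L. Semenov and V.~A. Uspensky, \emph{Mathematical metaphysics of randomness}, Theoret. Comput. Sci. 207 (1998), 263--317.

\bibitem{Nies} A.~Nies, \emph{Computability and Randomness}, Oxford University Press, 2009.

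\bibitem{P21} T.~Petrovi\'c, \emph{A universal pair of $1/2$-betting strategies}, Inform. and Comput. 281 (2021).

\bibitem{P24} T.~Petrovi\'c, \emph{Kolmogorov--Loveland betting strategies lose the Betting game on open sets}, arXiv preprint, 2024.

\end{thebibliography}

\end{document}
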